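\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}

\title[Deformations of Moishezon threefolds]
{On deformations of Moishezon threefolds with big anticanonical divisor}
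\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth compact complex $3$-fold with $-K_X$ big. We prove that a curve of positive canonical degree on $X$ is obstructed by some first order deformation of $X$, unless it lies on a surface in the non-ample locus of $-K_X$.

As an application, we extend the classification of Fano $3$-folds of Picard number one to Moishezon $3$-folds, up to deformation. A smooth Moishezon $3$-fold with $b_2=1$ and $c_1^3>0$ deforms to a small resolution of a terminal Fano $3$-fold. If instead $-K_X$ is big and $c_1^3\le 0$, then almost every small deformation lies outside Fujiki's class $\mathcal{C}$. We also prove a smoothing theorem for Gorenstein terminal $3$-folds whose anticanonical divisor need not be nef.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We work with complex analytic spaces. A {\it $3$-fold} is compact and irreducible, and it is smooth unless singularities are mentioned. A {\it curve} is compact, reduced and irreducible.

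A Fano $3$-fold has many deformations, and they can be used to remove its singular points. Namikawa \cite{Nam} did this for Gorenstein terminal singularities, and Sano \cite{Sano} for all terminal singularities other than quotient and $A_{1,2}/4$-singularities. There are related results when $-K_X$ is nef and big (\cite{Min}, \cite{SanoWeak}). Here we drop nefness, and show that deformations also remove the curves on which it fails.

\subsection{Moishezon $3$-folds with $b_2=1$}
A $3$-fold is {\it Moishezon} if it is bimeromorphic to a projective one. A projective $3$-fold with $b_2=1$ and $-K_X$ big is Fano, so it belongs to one of the $17$ families of Fano and Iskovskikh (\cite{IP}). For a Moishezon $3$-fold with the same properties, $-K_X$ need not be nef, and $(-K_X)^3$ and $b_3(X)$ are unbounded (Example \ref{eg:quadric}).

Koll\'ar \cite[Section 5.3]{Ko91} and Nakamura (cf.\ \cite{Nak87}) proved that the index of such a $3$-fold is at most $4$, and that indices $4$ and $3$ occur only for $\mathbb{P}^3$ and the quadric. Nakamura \cite{Nak96} studied certain cases of index $2$. The following theorem covers all indices.

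\begin{thm}\label{main}
Let $X$ be a Moishezon $3$-fold such that $b_2(X)=1$ and $-K_X$ is big. Then its Kuranishi family $\{X_t\}_{t\in S}$ has a smooth base. After shrinking $S$, the following hold.
\begin{enumerate}
\item[(i)] Suppose that $(-K_X)^3>0$. Then every $X_t$ is Moishezon. For $t$ outside a proper analytic subset of $S$, the divisor $-K_{X_t}$ is semiample and defines a small resolution $X_t\to\bar X_t$ of a Fano $3$-fold of Picard number one with factorial terminal singularities.
\item[(ii)] Suppose that $(-K_X)^3\le 0$. Then, for $t$ outside a set of measure zero, $X_t$ is not bimeromorphic to a K\"ahler manifold.
\end{enumerate}
\end{thm}

We count an isomorphism as a small resolution. Part (i) gives the following boundedness statement, whose hypotheses are purely numerical.

\begin{cor}\label{bounded}
Let $X$ be a Moishezon $3$-fold with $b_2(X)=1$ and $c_1(X)^3>0$. Then $X$ is simply connected, and there is a smooth Fano $3$-fold $V$ of Picard number one with the same index and degree such that $b_3(X)\le b_3(V)$. In particular, $c_1(X)^3\le 64$ and $b_3(X)\le 104$.
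\end{cor}

\begin{rem}
Campana \cite{Cam} and LeBrun--Poon \cite{LP} used special twistor spaces to show that the class $\mathcal{C}$ of manifolds bimeromorphic to K\"ahler manifolds is not stable under small deformations. By Theorem \ref{main}, for $3$-folds with $b_2=1$ and $-K_X$ big, this instability occurs exactly when $c_1^3\le0$.
\end{rem}

\subsection{Methods of the proof}
Let $\Gamma$ be a curve on a $3$-fold $X$, with ideal sheaf $I$ and normal sheaf $\cN_\Gamma:=\underline{\Hom}(I,\cO_\Gamma)$. The homomorphism $\Theta_X\to\cN_\Gamma$ induces the {\it obstruction map}
\[
o_\Gamma\colon H^1(X,\Theta_X)\to H^1(\Gamma,\cN_\Gamma).
\]
Its kernel consists of the first order deformations of $X$ to which $\Gamma$ lifts.

Suppose that $-K_X$ is big. We call $\Gamma$ {\it isolated} if it is an irreducible component of the non-ample locus of $-K_X$. We call $-K_X$ {\it ample in codimension one} if this locus contains no surface, which is automatic when $b_2(X)=1$. (Definition \ref{kodaira} makes these terms precise.) Section \ref{obstructionsection} proves the next theorem. It has no hypothesis on $b_2(X)$ or on the singularities of $\Gamma$.

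\begin{thm}\label{obstruction}
Let $X$ be a $3$-fold with $-K_X$ big, and let $\Gamma\subset X$ be an isolated curve with $K_X\cdot\Gamma>0$. Then $o_\Gamma\neq0$.
\end{thm}

This plays the role that the non-vanishing of the coboundary map of a singular point plays in \cite{NS} and \cite{Sano}. It has the following consequence for projective and non-projective $3$-folds of any Picard number.

\begin{cor}\label{general}
Let $X$ be a $3$-fold such that $-K_{X_t}$ is ample in codimension one for all small deformations $X_t$. Then a general $X_t$ is a small resolution of a Fano $3$-fold with Gorenstein terminal singularities. In particular, if $H^1(X,\Theta_X)=0$ and $-K_X$ is ample in codimension one, then $-K_X$ is nef.
\end{cor}

The proof of Theorem \ref{obstruction} runs as follows. If $o_\Gamma=0$, duality gives a class in $H^1(X\setminus\Gamma,\Omega^1_X\otimes\omega_X)$ with a pole along $\Gamma$. On the other hand, anti-pluricanonical sections must vanish along $\Gamma$. We show that, for suitable weights on the normal directions, they vanish enough to compensate for the pole (Proposition \ref{baseideal}). A logarithmic vanishing theorem then kills the class. Neither finite generation of the anticanonical ring of $X$ nor an antiflip of $\Gamma$ is needed.

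The general strategy comes from Namikawa--Steenbrink \cite{NS}. Filtrations along a rational curve by ideals of the form $(q,y^i)$ go back to Reid \cite{Reid} and Mori \cite{Mori}.

\subsection{Smoothing of Moishezon $3$-folds}
The same vanishing theorem extends Namikawa's smoothing theorem.

\begin{thm}\label{smoothing}
Let $X$ be a $3$-fold with Gorenstein terminal singularities such that $-K_X$ is ample in codimension one. Then $X$ has a smoothing. If moreover $b_2(X)=1$ and $(-K_X)^3>0$, then Theorem \ref{main} (i) applies to its smooth fibers.
\end{thm}

\begin{rem}
We do not treat non-Gorenstein points. In particular, we do not settle the $A_{1,2}/4$ case of the $\mathbb{Q}$-smoothing conjecture of \cite[4.8.3]{ABR}, which is left open in \cite{Sano}.
\end{rem}

\section{Calculation of obstruction maps}\label{obstructionsection}

In the first definition and lemma, $X$ may have Gorenstein terminal singularities. Throughout, we put $\cE:=\Omega^1_X\otimes\omega_X$.

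\begin{defn}\label{kodaira}
A {\it Kodaira decomposition} of $-K_X$ consists of a bimeromorphic morphism $\mu\colon W\to X$ from a projective manifold and an effective $\mathbb{Q}$-divisor $D$ on $W$ such that
\[
P:=-\mu^*K_X-D
\]
is ample. We put $\Delta:=\Supp D$ and $B:=\mu(\Delta)$.

The divisor $-K_X$ is big exactly when such a decomposition exists. It is {\it ample in codimension one} if there is one with $\dim B\le1$. A curve is {\it isolated} if it is an irreducible component of $B$ for some decomposition.
\end{defn}

Every curve contracted by $\mu$ is $D$-negative, so it lies in $\Delta$. Hence $\Delta=\mu^{-1}(B)$ and $W\setminus\Delta\simeq X\setminus B$. By considering strict transforms, we also see that
\begin{equation}\label{inB}
K_X\cdot\Gamma\ge0\ \Longrightarrow\ \Gamma\subset B.
\end{equation}
We may blow up centers in $\Delta$ and replace $D$ by its pull-back plus a small effective exceptional divisor. This does not change $B$. Thus we always assume that $\Delta$ is an SNC divisor, and we may make any ideal cosupported in $B$ invertible on $W$. For integers $k\ge1$, set
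\[
\cF:=\Omega^1_W(\log\Delta)(\mu^*K_X+\lfloor D\rfloor),\qquad
\cJ_k:=\mu_*\cO_W(K_{W/X}-\lfloor kD\rfloor)\subset\cO_X.
\]
The relative Kawamata--Viehweg vanishing theorem holds for projective morphisms of complex spaces (\cite{Nky}). It gives
\begin{equation}\label{pushforward}
R\mu_*\cO_W(K_W+\lceil kP\rceil)=\cJ_k\otimes\omega_X^{1-k}.
\end{equation}

\begin{lem}\label{vanishing}
\begin{enumerate}
\item[(i)] We have $H^1(W,\cF)=0$.
\item[(ii)] If $\dim B\le 1$, then the Kuranishi space of $X$ is smooth and $H^2(X,\omega_X^{-m})=0$ for all $m\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $P$ is ample and its fractional part is supported on $\Delta$, we have
\[
H^j(W,\Omega^l_W(\log\Delta)(\lceil P\rceil-\Delta))=0\quad\text{for } j+l>3
\]
by the fractional form of the Akizuki--Nakano--Steenbrink theorem (\cite[Theorem 2.1.1]{AMPW}). The case $j=l=2$ is Serre dual to the claim.

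(ii) The restriction $H^1(X,\cE)\to H^1(X\setminus B,\cE)$ factors through $H^1(W,\cF)$, so it is zero. Since $X$ has at most isolated hypersurface singularities, $\cE$ is reflexive, and so the restriction is injective. Hence $\Ext^2(\Omega^1_X,\cO_X)\simeq H^1(X,\cE)^*=0$, and deformations of $X$ are unobstructed.

By (\ref{pushforward}) and Kawamata--Viehweg vanishing on $W$, we have $H^2(X,\cJ_{m+1}\otimes\omega_X^{-m})=0$. The last claim follows, since $\cO_X/\cJ_{m+1}$ is supported in $B$.
\end{proof}

For the rest of this section, $X$ is smooth and $\Gamma$ is a curve which is an irreducible component of $B$ and satisfies
\[
n:=K_X\cdot\Gamma>0.
\]
Let $I$ be its ideal sheaf. Fix a positive multiple $m$ of $6$ such that $mD$ is integral and $mP$ is very ample. Let $\fb\subset\cO_X$ be the base ideal of the linear system
\[
H^0(W,\cO_W(mP))\subset H^0(X,\omega_X^{-m}).
\]
Then $\fb\cdot\cO_W=\cO_W(-mD)$, and $\cJ_k$ is the multiplier ideal of $\fb^{k/m}$. The subadditivity theorem $\cJ_{k+l}\subset\cJ_k\cdot\cJ_l$ of \cite{DEL} gives
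\begin{equation}\label{subadd}
\fb\subset\cJ_m\subset(\cJ_k)^{m/k}\qquad(k=1,2).
\end{equation}

We first localize Nadel vanishing at $\Gamma$.

\begin{lem}\label{localnadel}
Let $\mathcal{Q}$ be a coherent sheaf supported on $\Gamma$. If there is a homomorphism $\cJ_k\to\mathcal{Q}$ whose cokernel has finite support, then $H^1(X,\mathcal{Q}\otimes\omega_X^{1-k})=0$.
\end{lem}

\begin{proof}
We show that $\Gamma$ can be contracted. Let $\mathfrak{c}\supset\fb$ be the $\Gamma$-primary component of $\fb$. Let $\pi\colon X'\to X$ be the blow-up of $\mathfrak{c}$, and write $\mathfrak{c}\cdot\cO_{X'}=\cO_{X'}(-E)$. The line bundle
\[
L:=\cO_{X'}(-m\pi^*K_X-E)|_E
\]
is relatively ample over $\Gamma$. Since $\mathfrak{c}=\fb$ at all but finitely many points of $\Gamma$, the linear system above generates $L$ outside finitely many fibers. Hence $L$ is nef. As $K_X|_\Gamma$ is ample, it follows that $\cO_E(-E)=L\otimes\pi^*\omega_X^m$ is ample.

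By Grauert's criterion (\cite[\S3, Satz 8]{Gra}), a compact Cartier divisor with ample conormal bundle can be contracted. The contraction of $E$ factors through $X$, because $X$ is normal. We obtain a bimeromorphic morphism $g\colon X\to X_0$ which contracts exactly $\Gamma$.

Applying relative vanishing to $g\circ\mu$ and using (\ref{pushforward}), we get $R^1g_*(\cJ_k\otimes\omega_X^{1-k})=0$. The functor $R^1g_*$ is right exact on coherent sheaves, since the fibers of $g$ have dimension at most one. The lemma follows.
\end{proof}

The following estimate of the base ideal is the main step.

\begin{prop}\label{baseideal}
There are an integer $i\in\{1,2,3\}$ and an ideal $\fa\subset I$, cosupported on $\Gamma$, such that $\fb\subset\fa^{m/i}$ and one of the following holds.
\begin{enumerate}
\item[(a)] $i=1$ and $\fa=I$.
\item[(b)] $i\ge2$ and $\Gamma\simeq\mathbb{P}^1$. Near each point of $\Gamma$ there are coordinates $(x,y,q)$ with $I=(y,q)$ and $\fa=(y^i,q)$. The image of $\fa$ in $I/I^2$ is a line bundle of degree at least $2$.
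\end{enumerate}
\end{prop}

\begin{proof}
If $H^1(\Gamma,\cO_\Gamma)\neq0$, then $\cJ_1\subset I$ by Lemma \ref{localnadel}, and (\ref{subadd}) gives (a). So we may assume that $\Gamma\simeq\mathbb{P}^1$. Write
\[
I/I^2=\cO(a)\oplus\cO(b),\qquad a\le b,\qquad a+b=n+2.
\]
Then $b\ge2$ and $a\le n$. Let $\fa_2\subset I$ be the inverse image of the summand $\cO(b)$. It is locally of the form $(y^2,q)$, and $I/\fa_2\simeq\cO(a)$.

({\bf Case 1}) Assume that $a<0$. Then
\[
\chi\bigl((\cO_X/\fa_2)\otimes\omega_X^{-1}\bigr)=(1-n)+(1+a-n)<0.
\]
By Lemma \ref{localnadel}, the map $\cJ_2\to\cO_X/\fa_2$ is not generically surjective along $\Gamma$. Hence $\cJ_2\subset I$. Since $a-n\le-2$, we have $H^1(\Gamma,\cO(a-n))\neq0$, and the same lemma shows that $\cJ_2\to I/\fa_2$ is zero. Thus $\cJ_2\subset\fa_2$, and (\ref{subadd}) gives (b) with $i=2$.

For the remaining cases, we use a criterion. Let $\fa$ be any ideal of the local form $(y^i,q)$, $i\in\{2,3\}$, with image $\cO(b)$ in $I/I^2$. Put
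\begin{equation}\label{filtration}
F^j:=\sum_{r+is\ge j}I^r\fa^s,\qquad \Gr^j:=F^j/F^{j+1}.
\end{equation}
Locally this is the filtration by the weights $0,1,i$ of $x,y,q$. Hence $F^m=\fa^{m/i}$, there is an exact sequence
\begin{equation}\label{gri}
0\to\cO(ia)\to\Gr^i\to\cO(b)\to0,
\end{equation}
and $\Gr^{r+is}\simeq\cO(ra)\otimes\Sym^s\Gr^i$ for $0\le r<i$. Suppose that
\begin{equation}\label{criterion}
\text{both summands of $\Gr^i$ have degree at most $in$.}
\end{equation}
Since $a\le n$, all summands of $\Gr^j$ then have degree at most $jn$. Thus $H^0(\Gamma,\Gr^j\otimes\omega_X^{-m})=0$ for $j<m$, and $\fb\subset F^m=\fa^{m/i}$. So it is enough to find $\fa$ satisfying (\ref{criterion}).

({\bf Case 2}) Assume that $a\ge0$ and $(n,a)\neq(1,0)$. Then $2a\le2n$ and $b=n+2-a\le2n$. By (\ref{gri}), the ideal $\fa_2$ satisfies (\ref{criterion}).

({\bf Case 3}) Assume that $(n,a,b)=(1,0,3)$. For $\fa_2$, the sequence (\ref{gri}) gives $H^1(\Gamma,\Gr^2\otimes\cO(-1))=0$. Hence $\Gr^2$ is $\cO(1)\oplus\cO(2)$ or $\cO\oplus\cO(3)$. In the first case, $\fa_2$ satisfies (\ref{criterion}).

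In the second case, the summand $\cO(3)$ splits (\ref{gri}). Let $\fa_3$ be its inverse image in $F^2=\fa_2$. After replacing $q$ by $q+\lambda(x)y^2$, we have $\fa_3=(y^3,q)$ locally, and its image in $I/I^2$ is still $\cO(b)$. The sequence (\ref{gri}) for $\fa_3$ is an extension of $\cO(3)$ by $\cO$. So (\ref{criterion}) holds with $i=3$.
\end{proof}

Next we find the polar part of the class which we shall construct. Let $\omega_\Gamma$ be the dualizing sheaf of $\Gamma$.

\begin{lem}\label{alpha}
There is a section $\alpha\in H^0(\Gamma,I\otimes\omega_\Gamma)$ which is nonzero at a general point of $\Gamma$. In case (b) of Proposition \ref{baseideal}, we can choose $\alpha$ to be locally of the form $q\otimes\eta$.
\end{lem}

\begin{proof}
In case (b), take a nonzero section of $\cO(b)\otimes\omega_\Gamma\simeq\cO(b-2)$.

In general, $\Gamma$ is Cohen--Macaulay, so $I$ has projective dimension one. Hence $\underline{\Ext}^1(I,I)\simeq I\otimes\underline{\Ext}^1(I,\cO_X)$, where $\underline{\Ext}^1(I,\cO_X)\simeq\omega_\Gamma\otimes\omega_X^{-1}$ is annihilated by $I$. Applying $\underline{\Hom}(I,-)$ to $0\to I\to\cO_X\to\cO_\Gamma\to0$, we obtain $\cN_\Gamma\simeq\underline{\Ext}^1(I,I)$. Therefore
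\[
I\otimes\omega_\Gamma\simeq\cN_\Gamma\otimes\omega_X .
\]
This sheaf is torsion free of rank two on $\Gamma$, and $\chi(I\otimes\omega_\Gamma)=\chi(\cN_\Gamma)+2n$. We also have $\underline{\Hom}(I\otimes\omega_\Gamma,\omega_\Gamma)\simeq\cN_\Gamma$, so duality gives $\chi(I\otimes\omega_\Gamma)=-\chi(\cN_\Gamma)$. Hence $\chi(I\otimes\omega_\Gamma)=n>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Suppose that $o_\Gamma=0$. Take $i$, $\fa$ and $\alpha$ as in Proposition \ref{baseideal} and Lemma \ref{alpha}. After blowing up $W$ further, we may assume that $\fa\cdot\cO_W=\cO_W(-Z)$ for a divisor $Z$ supported on $\Delta$. The inclusion $\fb\subset\fa^{m/i}$ gives
\begin{equation}\label{ZleD}
Z/i\le D.
\end{equation}

({\bf Step 1}) We construct an extension of $I$ by $\cE$. The map $d\colon I/I^2\to\Omega^1_X|_\Gamma$ sends $\alpha$ to an element
\[
d\alpha\in H^0(\Gamma,\Omega^1_X\otimes\omega_\Gamma)\simeq\Ext^2(\cO_\Gamma,\cE)\simeq H^1(\Gamma,\Theta_X|_\Gamma)^*,
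\]
which is nonzero at a general point of $\Gamma$. As a homomorphism $\Theta_X|_\Gamma\to\omega_\Gamma$, it factors through $\cN_\Gamma$. Since $o_\Gamma=0$, it annihilates the image of $H^1(X,\Theta_X)$. In the exact sequence
\[
\Ext^1(I,\cE)\to\Ext^2(\cO_\Gamma,\cE)\to H^2(X,\cE),
\]
the second map is Serre dual to $H^1(X,\Theta_X)\to H^1(\Gamma,\Theta_X|_\Gamma)$. So there is an extension
\begin{equation}\label{extension}
0\to\cE\to\cG\xrightarrow{\ p\ }I\to0
\end{equation}
whose local class in $\underline{\Ext}^1(I,\cE)\simeq\Omega^1_X\otimes\omega_\Gamma$ is $d\alpha$. For local sections $u,v$ of $\cG$, put
\[
[u,v]:=p(v)u-p(u)v\in\cE.
\]

({\bf Step 2}) We estimate this bracket. Define $F^j$ by (\ref{filtration}), also when $i=1$, with $F^j=\cO_X$ for $j\le 0$. Put
\[
F^j\cE:=\Bigl(F^j\cdot\Omega^1_X+\sum_{k\ge1}F^{j-k}\cdot dF^k\Bigr)\otimes\omega_X.
\]
We claim that there is an $\cO_X$-submodule $\cG'\subset\cG$ such that
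\begin{equation}\label{bracket}
p(\cG')=\fa,\qquad[\cG',\cG']\subset F^{2i-1}\cE.
\end{equation}

In case (a), take $\cG'=\cG$. Locally $d\alpha=\sum df_l\otimes\eta_l$ with $f_l\in I$, so $d\alpha$ comes from $\underline{\Ext}^1(I,F^1\cE)$. Thus locally $\cG=\cG_0+\cE$, where $\cG_0$ is an extension of $I$ by $F^1\cE$. Both $[\cG_0,\cG_0]$ and $[\cE,\cG]=I\cE$ lie in $F^1\cE$, which proves (\ref{bracket}).

In case (b), take
\[
\cG':=\{u\in\cG\mid p(u)\in\fa,\ [u,\cG]\subset F^i\cE\}.
\]
We check (\ref{bracket}) in the coordinates $(x,y,q)$, with $\omega_X$ trivialized. Then
\[
F^j\cE=F^jdx\oplus F^{j-1}dy\oplus F^{j-i}dq.
\]
Let $\tilde y,\tilde q\in\cG$ be lifts of $y,q$. The Koszul resolution of $I$ identifies the local class of (\ref{extension}) with $\pm[\tilde q,\tilde y]\in\cE/I\cE$. By the choice of $\alpha$, we can adjust the lifts so that $[\tilde q,\tilde y]=h\,dq$ for a function $h$. Then $\tilde q$ and $y^{i-1}\tilde y$ lie in $\cG'$, so $p(\cG')=\fa$. The module $\cG'$ is generated by these two sections and $\cG'\cap\cE$. A section $e$ of $\cG'\cap\cE$ satisfies $ye=[e,\tilde y]\in F^i\cE$, so $e\in F^{i-1}\cE$. Now (\ref{bracket}) follows from
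\[
[\tilde q,y^{i-1}\tilde y]=hy^{i-1}dq,\qquad[e,u]=p(u)e\in\fa\cdot F^{i-1}\cE\quad(u\in\cG').
\]

({\bf Step 3}) We pass to $W$. Since $I^i\subset\fa$, the pull-back of any $f\in F^k$ vanishes along $\lceil kZ/i\rceil$. Hence $\mu^*df$ is a section of $\Omega^1_W(\log\Delta)(-\lceil kZ/i\rceil)$. It follows that sections of $F^{2i-1}\cE$ pull back to sections of
\begin{equation}\label{pole}
\Omega^1_W(\log\Delta)\bigl(\mu^*K_X-2Z+\lfloor Z/i\rfloor\bigr)\subset\cF(-2Z),
\end{equation}
where the inclusion holds by (\ref{ZleD}).

Choose an open cover $\{W_\lambda\}$ of $W$ and local sections $u_\lambda$ of $\cG'$ such that $\mu^*p(u_\lambda)$ generates $\cO_W(-Z)$ on $W_\lambda$. On $W_\lambda\setminus\Delta\subset X\setminus B$, the section $\sigma_\lambda:=u_\lambda/p(u_\lambda)$ of $\cG$ lifts $1$. By (\ref{bracket}) and (\ref{pole}), the differences
\[
\sigma_\lambda-\sigma_\kappa=\frac{[u_\lambda,u_\kappa]}{p(u_\lambda)p(u_\kappa)}
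\]
extend to a \v{C}ech cocycle of $\cF$ on $W$. By Lemma \ref{vanishing} (i), it has the form $c_\lambda-c_\kappa$ with $c_\lambda\in H^0(W_\lambda,\cF)$. The sections $\sigma_\lambda-c_\lambda$ glue, and they split (\ref{extension}) over $X\setminus B$.

Near a general point of $\Gamma$ we have $B=\Gamma$. There the resulting retraction $\cG\to\cE$ extends across $\Gamma$ by Hartogs' theorem, because $\cE$ is locally free. So the local class $d\alpha$ vanishes at a general point of $\Gamma$. This contradicts Step 1.
\end{proof}

\begin{rem}
The curve must be isolated. The $3$-fold $X=\mathbb{P}(\cO\oplus\cO(4))$ over $\mathbb{P}^2$ has $-K_X$ big and $H^1(X,\Theta_X)=0$, while a line in the negative section has canonical degree $1$.
\end{rem}

\section{Application to deformation problems}

We first deduce the geometric form of Theorem \ref{obstruction}.

\begin{prop}\label{family}
Let $f\colon\mathcal{X}\to S$ be a smooth proper family of $3$-folds over a ball, whose Kodaira--Spencer map is surjective at every point. Then there is a set $\Sigma\subset S$ of measure zero with the following property. If $t\notin\Sigma$ and $-K_{X_t}$ is ample in codimension one, then $-K_{X_t}$ is semiample. If such a point $t$ exists, then $-K_{X_s}$ is semiample and big for all $s$ outside a proper analytic subset of $S$.
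\end{prop}

\begin{proof}
The relative Douady space of $f$ has countably many irreducible components (\cite{Fuj}). Hence it is a countable union of locally closed complex manifolds $T_j$. Let $\Sigma$ be the union of the sets of critical values of the maps $T_j\to S$. It has measure zero by Sard's theorem.

Let $t\notin\Sigma$ and let $\Gamma\subset X_t$ be a curve, say $[\Gamma]\in T_j$. Every tangent vector of $S$ at $t$ lifts to $T_j$ at $[\Gamma]$. Thus $\Gamma$ lifts to every first order deformation of $X_t$, that is, $o_\Gamma=0$.

Now let $\mu\colon W\to X_t$ be a Kodaira decomposition with $\dim B\le1$. By (\ref{inB}), a curve of positive canonical degree would be isolated. By Theorem \ref{obstruction}, there is no such curve. Hence $M:=-\mu^*K_{X_t}$ is nef and big. Choose an effective $\Lambda\sim_{\mathbb{Q}}2M$ such that $(W,\Lambda)$ is klt. Then
\[
K_W+\Lambda\sim_{\mathbb{Q}}M+K_{W/X_t},
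\]
and $K_{W/X_t}$ is effective and $\mu$-exceptional. The canonical ring of a projective klt pair is finitely generated (\cite{BCHM}), so the section ring of $M$ is finitely generated. A nef and big divisor with this property is semiample (\cite[Theorem 2.3.15]{Laz}). Hence $-K_{X_t}$ is semiample and $(-K_{X_t})^3>0$.

Take $l>0$ such that $|{-}lK_{X_t}|$ is free. We have
\[
H^1(X_t,\omega_{X_t}^{-l})=H^1(W,\cO_W(K_W+(l+1)M))=0,
\]
so all sections of $\omega_{X_t}^{-l}$ extend to nearby fibers. The support of the cokernel of $f^*f_*\omega_{\mathcal{X}/S}^{-l}\to\omega_{\mathcal{X}/S}^{-l}$ therefore maps onto an analytic subset of $S$ which misses $t$. Outside this subset, $|{-}lK_{X_s}|$ is free and has positive degree.
\end{proof}

The next two lemmas collect known facts (cf.\ \cite[Section 5.3]{Ko91}). We include the arguments.

\begin{lem}\label{rankone}
Let $X$ be a Moishezon $3$-fold with $b_2(X)=1$ and $c_1(X)\neq0$ in $H^2(X,\mathbb{Q})$. Then either $-K_X$ is ample in codimension one, or $K_X$ is nef and big.
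\end{lem}

\begin{proof}
Take a bimeromorphic morphism $\mu\colon W\to X$ from a projective manifold and a general very ample divisor $H$ on $W$. Write $\mu^*\mu_*H=H+E$, where $E$ is effective and exceptional. The class of $\mu_*H$ is nonzero, so $K_X\equiv k\,\mu_*H$ for a rational number $k\neq0$.

If $k<0$, then $D=-kE$ gives a Kodaira decomposition with $\dim B\le1$. If $k>0$, then $K_X$ is big, and every $K_X$-negative curve is one of the finitely many curves in $\mu(E)$. But a $K_X$-negative curve $\Gamma$ on a smooth $3$-fold moves in a family of dimension at least $-K_X\cdot\Gamma$ (\cite[Section II.1]{Ko96}). So $K_X$ is nef.
\end{proof}

\begin{lem}\label{model}
Let $X$ be a $3$-fold such that $-K_X$ is semiample and ample in codimension one. Then the anticanonical morphism $\psi\colon X\to\bar X$ is a small resolution of a Fano $3$-fold with Gorenstein terminal singularities. If $b_2(X)=1$, then $\Cl\bar X=\Pic\bar X\simeq\Pic X$.
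\end{lem}

\begin{proof}
The contracted curves lie in $B$ by (\ref{inB}), so $\psi$ is small. Since $K_X=\psi^*K_{\bar X}$, the variety $\bar X$ is Fano and terminal. In particular $R^1\psi_*\cO_X=0$, and the nontrivial fibers are trees of smooth rational curves. By the exponential sequence, a line bundle of degree zero on all contracted curves is trivial near each fiber, so it descends to $\bar X$. This applies to $\omega_X$, and to every line bundle when $b_2(X)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{general}]
The Kuranishi space is smooth by Lemma \ref{vanishing} (ii). By openness of versality, we can shrink it so that the Kodaira--Spencer map is everywhere surjective. Now apply Proposition \ref{family} and Lemma \ref{model}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{rankone}, $-K_X$ is ample in codimension one. As in the previous proof, we may take $S$ to be a ball to which Proposition \ref{family} applies. All fibers have $b_2=1$, $c_1\neq0$ and the same Chern numbers.

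(i) Fix $m\ge0$. By Lemma \ref{vanishing} (ii) and semicontinuity, $H^2(X_t,\omega_{X_t}^{-m})=0$ for general $t$. Hence
\begin{equation}\label{growth}
h^0(X_t,\omega_{X_t}^{-m})\ge\chi(X,\omega_X^{-m})=\frac{(-K_X)^3}{6}m^3+O(m^2)
\end{equation}
for general $t$, and then for all $t$ by semicontinuity. Thus $-K_{X_t}$ is big and $X_t$ is Moishezon for every $t$. By Lemma \ref{rankone}, $-K_{X_t}$ is ample in codimension one. Proposition \ref{family} and Lemma \ref{model} now give (i).

(ii) Outside a countable union of proper analytic subsets of $S$, semicontinuity gives
\[
H^2(X_t,\cO_{X_t})=0,\qquad H^0(X_t,\omega_{X_t}^m)=0\quad\text{for all }m>0.
\]
Take such a point $t\notin\Sigma$, and suppose that $X_t$ is bimeromorphic to a K\"ahler manifold $Y$. Then $H^2(Y,\cO_Y)=0$, so $Y$ is projective by Kodaira's theorem and $X_t$ is Moishezon. Since $K_{X_t}$ is not big, Lemma \ref{rankone} shows that $-K_{X_t}$ is ample in codimension one. By Proposition \ref{family}, it is semiample and big. This contradicts $(-K_X)^3\le0$.
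\end{proof}

\begin{proof}[Proof of Corollary \ref{bounded}]
Since $K_X^3<0$, Lemma \ref{rankone} shows that $-K_X$ is big. The assertions are invariant under deformation. So by Theorem \ref{main} (i), we may assume that there is a small resolution $\psi\colon X\to\bar X$ as in Lemma \ref{model}. A Gorenstein terminal Fano $3$-fold deforms to a smooth Fano $3$-fold (\cite{Nam}). Let $V$ be such a smoothing of $\bar X$.

Up to homotopy, $\bar X$ is obtained from $X$ by collapsing trees of $2$-spheres, and from $V$ by collapsing Milnor fibers, which are bouquets of $3$-spheres. Hence $\pi_1(X)\simeq\pi_1(\bar X)\simeq\pi_1(V)=1$ and $H^2(\bar X,\mathbb{Z})\simeq H^2(V,\mathbb{Z})$. The higher cohomology of $\cO_X$ and $\cO_{\bar X}$ vanishes, so Lemma \ref{model} gives $H^2(\bar X,\mathbb{Z})\simeq H^2(X,\mathbb{Z})$. These isomorphisms preserve $c_1$ and the cubic form. Thus $X$ and $V$ have the same index and degree.

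Let $\sigma$ be the number of curves contracted by $\psi$, and let $\mu_p$ be the Milnor number of a singular point $p\in\bar X$. Comparing Euler numbers, we get
\[
b_3(V)=b_3(X)+\sigma+\sum_p\mu_p\ge b_3(X).
\]
The bounds $64$ and $104$ are read off from the table in \cite[\S12.2]{IP}.
\end{proof}

\begin{eg}\label{eg:quadric}
Both cases of Theorem \ref{main} occur with $-K_X$ not nef. We recall a construction used by Nakamura and Koll\'ar (see \cite[1.4.1]{Bon}).

For $k\ge4$, let $C$ be a smooth curve of type $(3,k)$ on a smooth quadric in $\mathbb{P}^3$. Let $Y$ be the blow-up of $\mathbb{P}^3$ along $C$ and $H$ the pull-back of a plane. The strict transform $Q$ of the quadric has normal bundle of type $(-1,2-k)$. So it can be blown down to a curve $\Gamma\simeq\mathbb{P}^1$ on a smooth Moishezon $3$-fold $X_k$ with $b_2(X_k)=1$. The pull-back of $-K_{X_k}$ to $Y$ is $2(H+Q)$, which is big, and
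\[
K_{X_k}\cdot\Gamma=2k-6,\qquad(-K_{X_k})^3=8(6-k),\qquad b_3(X_k)=4k-4.
\]
Hence $X_4$ and $X_5$ deform to small resolutions of del Pezzo $3$-folds of degrees $2$ and $1$. For $k\ge6$, almost every small deformation of $X_k$ lies outside the class $\mathcal{C}$.
\end{eg}

Finally, we treat singular $3$-folds. Once Lemma \ref{vanishing} is available, the argument follows \cite{NS} and \cite{Nam}; see also \cite{FL}.

\begin{proof}[Proof of Theorem \ref{smoothing}]
Let $X'$ be the smooth locus of $X$. Let $\nu\colon\tilde X\to X$ be a resolution which is an isomorphism over $X'$, with SNC exceptional divisor $E=\sum_pE_p$, where $p$ runs over the singular points. Take a Kodaira decomposition with $\dim B\le1$ such that $\mu$ factors through $\nu$. Put
\[
\mathcal{S}:=\Omega^2_{\tilde X}(\log E)(-E-\nu^*K_X),\qquad
\mathcal{S}':=\Omega^1_{\tilde X}(\log E)(\nu^*K_X).
\]

The sheaf $\mathcal{S}'$ pulls back into $\cF$. By Lemma \ref{vanishing} (i), every class in $H^1(\tilde X,\mathcal{S}')$ vanishes on $X\setminus B$. Since $\dim B\le1$, it vanishes on $X'$, and so it comes from $H^1_E(\tilde X,\mathcal{S}')$. This group is dual to $H^0(X,R^2\nu_*\mathcal{S})$, which is zero by the vanishing $R^j\nu_*\Omega^l_{\tilde X}(\log E)(-E)=0$ for $j+l>3$ (\cite{St}). Hence $H^2(\tilde X,\mathcal{S})\simeq H^1(\tilde X,\mathcal{S}')^*=0$, and the coboundary map
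\[
\Ext^1(\Omega^1_X,\cO_X)\simeq H^1(X',\Theta_{X'})\to\bigoplus_pH^2_{E_p}(\tilde X,\mathcal{S})
\]
is surjective.

This map factors through the local coboundary maps $\tau_p\colon T^1_{(X,p)}\to H^2_{E_p}(\tilde X,\mathcal{S})$. Each $\tau_p$ is $\cO_{X,p}$-linear and nonzero (\cite[Theorem 1.1]{NS}, \cite[Proposition 2.4]{Sano}). Since $(X,p)$ is a hypersurface singularity, $T^1_{(X,p)}$ has a single generator $\varepsilon_p$, and $\ker\tau_p\subset\mathfrak{m}_pT^1_{(X,p)}$. Choose a global class with image $(\tau_p(\varepsilon_p))_p$. It generates $T^1_{(X,p)}$ for every $p$. By Lemma \ref{vanishing} (ii), it is tangent to a deformation of $X$ over a disc. The total space is smooth along $X$, so the nearby fibers $X_t$, $t\neq0$, are smooth.

The Milnor fibers are $2$-connected, so $b_2(X_t)=b_2(X)$. If $(-K_X)^3>0$, then Lemma \ref{vanishing} (ii) gives (\ref{growth}) for this family, and $-K_{X_t}$ is big. This proves the last assertion.
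\end{proof}

\end{document}
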